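\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{corr}[prop]{Corollary}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\avg}{avg}

\title[Ergodicity of strong unstable foliations]{Ergodicity of strong unstable foliations for Anosov diffeomorphisms of tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $A$ be an irreducible hyperbolic automorphism of $\T^d$ whose weakest expanding direction is one-dimensional. We prove that for every smooth diffeomorphism $C^1$-close to $A$, every strong unstable foliation is ergodic. This holds for the SRB measure and for the equilibrium state of the center Jacobian, which is a measure of maximal unstable entropy. The center may have any dimension, and no genericity, bunching or non-integrability is assumed. In particular, almost every strong unstable leaf is dense. We also show that the action defined by the Margulis measures is either linear or weakly mixing. On $\T^3$, closeness to $A$ is not needed.
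\end{abstract}
\maketitle

\section{Introduction}
\subsection{Anosov diffeomorphisms near an irreducible automorphism}
Let $A\in\mathrm{GL}_d(\Z)$ be hyperbolic and \emph{irreducible}, meaning that its characteristic polynomial is irreducible over $\mathbb Q$. Let $e^{\chi_1}<\dots<e^{\chi_\ell}$ be the distinct moduli of its expanding eigenvalues, with $\ell\geq2$, and let
$$\R^d=E_s^A\oplus E_1^A\oplus\dots\oplus E_\ell^A$$
be the corresponding splitting. A diffeomorphism $f$ which is $C^1$-close to $A$ has a dominated splitting $E_s\oplus E_1\oplus\dots\oplus E_\ell$, and $h\circ f=A\circ h$ for a homeomorphism $h$ homotopic to the identity. Each choice of $1\leq k<\ell$ makes $f$ partially hyperbolic with expanding center:
$$E_c:=E_1\oplus\dots\oplus E_k,\qquad E_u:=E_{k+1}\oplus\dots\oplus E_\ell,\qquad E_{cu}:=E_c\oplus E_u.$$
The bundle $E_u$ is tangent to the \emph{strong unstable foliation} $\W^u$. For $A$, this is an ergodic linear foliation. In general $h$ does not send $\W^u$ to it, so structural stability does not describe the dynamics of $\W^u$.

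As in \cite{Hu1}, we write $\mathcal A^\infty_+(\T^3)$ for the set of smooth, orientation preserving Anosov diffeomorphisms of $\T^3$ which are partially hyperbolic with expanding center. Their linear parts are irreducible, with $\ell=2$ and $k=1$.

\subsection{Ergodicity}
Two invariant measures are naturally attached to $\W^u$. The first is the SRB measure $\mu_{\rm SRB}$, which is the volume when $f$ is conservative. The second is the equilibrium state $\mu_{J^c_f}$ of $J^c_f:=-\ln|\det df|_{E_c}|$. Humbert \cite{Hu1,Hu2} proved that it has maximal unstable entropy. We say that $\W^u$ is \emph{ergodic} for $\mu$ if every measurable union of leaves has measure $0$ or $1$.

\begin{theo}[Ergodicity]\label{thA}
Let $A\in\mathrm{GL}_d(\Z)$ be hyperbolic and irreducible, with $\dim E_1^A=1$. There is a $C^1$-neighborhood $\mathcal U$ of $A$ in $\mathrm{Diffeo}^\infty(\T^d)$ such that, for every $f\in\mathcal U$ and every $1\leq k<\ell$, the foliation $\W^u$ is ergodic for $\mu_{\rm SRB}$ and for $\mu_{J^c_f}$. The same conclusion holds for every $f\in\mathcal A_+^\infty(\T^3)$.
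\end{theo}

The spaces $E_s^A,E_2^A,\dots,E_\ell^A$ may have any dimension. Irreducibility cannot be dropped, as products of automorphisms show. Theorem \ref{thA} extends to strong foliations Anosov's theorem on the metric transitivity of the full unstable foliation \cite{An}. It is also a nonlinear counterpart of the Mautner phenomenon \cite{Mo}.

\begin{corr}\label{cor}
For $f$ as in Theorem \ref{thA}, the points whose strong unstable leaf is dense form a dense $G_\delta$ set, which has full measure for $\mu_{\rm SRB}$ and for $\mu_{J^c_f}$.
\end{corr}

The existence of a dense leaf was conjectured by Gogolev, Maimon and Kolmogorov \cite[Conjecture 1.1]{GMK} for analytic perturbations of an automorphism of $\T^3$. Corollary \ref{cor} gives it for smooth perturbations in every dimension.

\subsection{The Margulis action}
In the universal cover, the $E_u^A$-component of $h$ maps each leaf of $\W^u$ homeomorphically onto $E_u^A$. Translating this coordinate defines a continuous action $(\varphi_t)_{t\in E_u^A}$ on $\T^d$. Its orbits are the leaves of $\W^u$, and $f\circ\varphi_t=\varphi_{At}\circ f$. Lebesgue measure on its orbits is a Margulis system in the sense of \cite{Hu1,Hu2}, so we call $\varphi$ the \emph{Margulis action}. It preserves $\mu_{J^c_f}$, see \S\ref{secmeas}. By Theorem \ref{thA} and the ergodic theorem, $\mu_{J^c_f}$-almost every leaf equidistributes:
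$$\forall G\in C^0(\T^d),\qquad \lim_{R\to+\infty}\ \avg_{|t|\leq R}G(\varphi_tx)=\mu_{J^c_f}(G).$$

\begin{theo}[Linear or weakly mixing]\label{thB}
For $f$ as in Theorem \ref{thA}, exactly one of the following holds:
\begin{itemize}
\item $h$ sends $\W^u$ to the linear foliation parallel to $E_u^A$, and conjugates $\varphi$ to an action by translations;
\item $\varphi$ is weakly mixing for $\mu_{J^c_f}$.
\end{itemize}
\end{theo}

On $\T^3$, the first case occurs exactly when $E_s$ and $E_u$ are jointly integrable \cite{RGZ}. Thus the Margulis flow of every other $f\in\mathcal A^\infty_+(\T^3)$ is weakly mixing.

\subsection{Comparison with existing results}
\subsubsection{Density of leaves}
Transitivity of invariant foliations near an irreducible automorphism appears as a hypothesis in Gogolev's work on smooth conjugacy \cite{Go}. When $\dim E_c=1$, Avila, Crovisier and Wilkinson \cite{ACW} gave a robust criterion for minimality of $\W^u$. With Eskin, Potrie and Zhang, they announced that $\W^u$ is always minimal on $\T^3$. Their criterion uses crossings of leaves, which are specific to a one-dimensional center. When $\dim E_c\geq2$, we know of no published result giving even one dense leaf for all $f$ near $A$.

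\subsubsection{Measure rigidity}
Katz \cite{Ka} and Brown, Eskin, Filip and Rodriguez Hertz \cite{BEFRH} obtain extra invariance of $u$-Gibbs measures from a quantitative non-integrability hypothesis. Alvarez, Leguil, Obata and Santiago \cite{ALOS} treat non jointly integrable maps of $\T^3$ which are close to conservative ones. These works compare strong unstable leaves through points of a common stable leaf. We mostly compare leaves inside a single unstable leaf, where $\W^u$ is smooth, and we use arithmetic when these leaves do not diverge. This is why no non-integrability hypothesis is needed.

Our conclusion concerns almost every leaf. We do not prove minimality, nor the uniqueness of the measure of maximal unstable entropy asked about in \cite{Hu1}. We also do not know how to remove the hypothesis $\dim E^A_1=1$.

\subsubsection{Margulis measures and rigidity}
Margulis systems for expanding foliations are constructed in \cite{Hu1,Hu2,BSYY}. Theorem \ref{thB} may be compared with Marcus' theorem on mixing of horocycle flows \cite{Ma}. Proposition \ref{proprig} below is a variant of the rigidity results of \cite{GaSh,GoSh,KS3}, and the end of its proof follows an idea of \cite{Go}. The entropy lower bound in \S\ref{seclin} is in the spirit of Garsia \cite{Gar}. In \S\ref{secwm} we use the classical Pisot-type criterion for eigenvalues of self-similar flows.

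\subsection{Structure of the paper}
In \S\ref{secprel} we fix coordinates and recall properties of the two measures. In \S\ref{secshear} we show that, at each rate $\chi_j$, either nearby leaves diverge or the foliation is linear in the corresponding coordinate. We deduce that continuous first integrals are constant, and then that these linear coordinates are differentiable along unstable leaves.

This gives a finite chain of absolutely continuous foliations, starting at $\W^u$ and ending at a linear foliation. In \S\ref{secmeasint} we prove Theorem \ref{thA} in three steps:
\begin{itemize}
\item the linear foliation is ergodic, by an entropy argument;
\item at a rate $\chi_j$ with $j\geq2$, measurable first integrals gain invariance, because holonomies shear the slower directions into $E_j$;
\item at the rate $\chi_1$ there is no slower direction, and we use instead the asymptotic variance of the weakest expansion.
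\end{itemize}
Theorem \ref{thB} is proved in \S\ref{secwm}.

\section{Preliminaries}\label{secprel}
We fix $f$ and $k$ as in Theorem \ref{thA}. We work in the universal cover and view functions on $\T^d$ as periodic functions. We write $E_{>j}:=E_{j+1}\oplus\dots\oplus E_\ell$, $E_{\leq j}:=E_1\oplus\dots\oplus E_j$, and so on. Birkhoff sums are denoted by $F^{(n)}:=\sum_{i<n}F\circ f^i$. Constants $C,c>0$ may depend on $f$.

The matrix $A$ has simple eigenvalues, so there is a Euclidean norm with $|Av|=e^{\chi_j}|v|$ on $E_j^A$. For $f\in\mathcal U$ we have
\begin{equation}\label{eqeps}
e^{\chi_j-\eps}|v|\leq|df(v)|\leq e^{\chi_j+\eps}|v|,\qquad v\in E_j,
\end{equation}
with $\eps$ as small as we wish. For $f\in\mathcal A^\infty_+(\T^3)$, only the case $j\leq1$ of the arguments below is needed. It does not use \eqref{eqeps}, and we take an adapted metric instead.

We shall often use two elementary facts.
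\begin{itemize}
\item[(A1)] A nonzero $A$-invariant subspace is dense in $\T^d$. Indeed, its closure is an invariant subtorus.
\item[(A2)] A closed subgroup $\Lambda$ of $E^A_{cu}$, or of an invariant quotient of $E^A_{cu}$, with $A\Lambda=\Lambda$ is a subspace. Indeed, for $v\in\Lambda$, the vector $A^{-n}v$ eventually lies in the identity component of $\Lambda$.
\end{itemize}

\subsection{Linear coordinates}
Let $z:\R^d\to\R^d$ be a lift of $h$, with $z\circ f=A\circ z$ and $z(x+\gamma)=z(x)+\gamma$ for $\gamma\in\Z^d$. Its components are denoted by $z_s,z_j,z_{>j}$. The following facts are standard, see \cite{HPS,Go,GKS,FPS}, and \cite{Po} for $\T^3$.
\begin{itemize}
\item The unstable leaves $\W^{cu}$ are the level sets of $z_s$.
\item The bundle $E_{\leq j}$ is tangent to a foliation $\W^{\leq j}$ with $C^1$ leaves, which are the level sets of $(z_s,z_{>j})$.
\item The bundle $E_{>j}$ is tangent to a foliation $\W^{>j}$, which is uniformly smooth inside each unstable leaf.
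\item Inside an unstable leaf, each leaf of $\W^{>j}$ meets each leaf of $\W^{\leq j}$ exactly once.
\end{itemize}
We set $\W^j:=\W^{\leq j}\cap\W^{\geq j}$. For $j\geq2$, a $C^1$ curve tangent to $E_{<j}$ lies in a leaf of $\W^{<j}$. Indeed, its iterates have length $O(e^{(\chi_{j-1}+\eps)n})$, and $z-\mathrm{Id}$ is bounded.

For $0\leq j\leq k$ and $t\in E_{>j}^A$, let $\varphi^j_t(x)$ be the point of $\W^{>j}(x)$ whose $z_{>j}$-coordinate is $z_{>j}(x)+t$. This is a continuous action which descends to $\T^d$, and $f\circ\varphi^j_t=\varphi^j_{At}\circ f$. The action $\varphi^0$ is by translations in the coordinate $z$, and $\varphi^k=\varphi$.

\subsection{Affine structures}
Fix $1\leq j\leq k$, and let $\pi_x$ be the projection onto $E_j(x)$ along the other bundles. The cocycle $df|_{E_j}$ is scalar or almost conformal, so it has holonomies \cite{KS1}. For $y\in\W^{cu}(x)$ they are given by
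$$P_{x,y}:=\lim_{n\to+\infty}df^n\circ\pi_{f^{-n}y}\circ df^{-n}:E_j(x)\to E_j(y),$$
and there is a symmetric formula along stable leaves. Viewed on the bundle $E_{\geq j}/E_{>j}$, they are smooth along unstable leaves.

We also use the lowest block of the non-stationary normal form \cite{KS2}:
$$\zeta_x:\W^{\geq j}(x)\to E_j(x),\qquad \zeta_x(y):=\lim_{n\to+\infty}df^n\,\pi_{f^{-n}x}(f^{-n}y-f^{-n}x).$$
This map is smooth and depends continuously on $x$. Its differential at $y$ is $P_{y,x}$ on $E_j(y)$ and $0$ on $E_{>j}(y)$. It restricts to a $C^1$ diffeomorphism from $\W^j(x)$ onto $E_j(x)$, and
\begin{equation}\label{eqaff}
\zeta_{fx}\circ f=df_x\circ\zeta_x,\qquad \zeta_x=\zeta_x(y)+P_{y,x}\circ\zeta_y .
\end{equation}

The invariant bundles, the maps $z^{\pm1}$, $P$, $\zeta$, and the shear $\sigma$ of \S\ref{secshear} are exponentially fast limits of maps whose H\"older norms grow at most exponentially. For $f\in\mathcal U$, both rates are controlled by $A$. These objects are therefore H\"older, with an exponent depending only on $A$. We write $\alpha$ for such an exponent, which we may decrease finitely many times. We take $\eps$ small in terms of $\alpha$ and $A$.

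We call a subbundle $S\subset E_j$ \emph{admissible} if it is continuous and invariant under $df$ and under both families of holonomies. It is then $\alpha$-H\"older. Moreover, $S\oplus E_{>j}$ is tangent to the foliation
$$\W^S(x):=\zeta_x^{-1}(S(x)),$$
which is smooth inside each unstable leaf.

\begin{lemm}\label{lemadm}
Let $f\in\mathcal U$ and let $O\subset\T^d$ be a nonempty invariant open set. Every $df$-invariant, locally $\alpha$-H\"older subbundle $S$ of $E_j|_O$ extends to an admissible bundle.
\end{lemm}
\begin{proof}
Let $X\subset O$ be the dense set of points whose forward and backward orbits are both dense. Let $x\in X$ and $y\in\W^s(x)$. For infinitely many $n$, both $f^nx$ and $f^ny$ lie in a fixed compact ball of $O$. The angle between $S(f^nx)$ and $S(f^ny)$ is then $O(d(f^nx,f^ny)^\alpha)$. Since $df^{-n}|_{E_j}$ distorts angles by at most $e^{2\eps n}$, we get $P_{x,y}S(x)=S(y)$. The same holds for $y\in\W^{cu}(x)$. By the local product structure, $S|_X$ is uniformly continuous, and its continuous extension is admissible.
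\end{proof}

\subsection{The two equilibrium states}\label{secmeas}
From now on, $\mu$ is $\mu_{\rm SRB}$ or $\mu_{J^c_f}$. Each unstable leaf $W$ carries a leafwise measure $\mu_W$, defined up to a constant factor, and $f_*\mu_W$ is proportional to $\mu_{fW}$. For $\mu_{\rm SRB}$, its density with respect to the leaf volume is
$$y\mapsto\prod_{n\geq1}\frac{|\det df|_{E_{cu}}(f^{-n}x)|}{|\det df|_{E_{cu}}(f^{-n}y)|},$$
where $x\in W$ is a base point. The same formula with $E_c$ in place of $E_{cu}$ defines measures on the center leaves of $W$ which are invariant under $\W^u$-holonomy, and hence a measure $\nu$ on $W/\W^u$. For $\mu_{J^c_f}$ we have
$$\mu_W=\nu\otimes dz_{>k}\quad\text{on}\quad W\simeq (W/\W^u)\times E_u^A.$$
Indeed, this family has Jacobian $e^{-J^c_f}|\det A|_{E_u^A}|$, so it has the Gibbs property for $J_f^c$. Its density with respect to the leafwise measures of $\mu_{J^c_f}$ is then bounded and $f$-invariant, hence constant. In particular, $\varphi$ preserves $\mu_{J^c_f}$.

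In both cases we obtain the following property.
\begin{itemize}
\item[(G0)] A local $C^{1+\alpha}$ submersion of $W$ which is constant along $\W^u$ can be completed to a bi-H\"older chart in which $\mu_W$ has a positive H\"older density, with uniform bounds.
\end{itemize}
The coordinates along $\W^u$ are smooth ones for $\mu_{\rm SRB}$, and $z_{>k}$ for $\mu_{J^c_f}$.

We use the boxes
$$B_n(x,r):=\{y\in\W^{cu}(x):|A^n(z(y)-z(x))|<r\,r_0\}=f^{-n}B_0(f^nx,r),$$
where $r_0$ is so small that $B_0(x,4)$ always lies in a chart. The measures of $B_n(x,1)$ and $B_n(x,4)$ are uniformly comparable. We also need the following classical properties of equilibrium states of H\"older potentials \cite{Bo,PP}. Here $J$ is any H\"older function on $\T^d$.
\begin{itemize}
\item[(G1)] The measure $\mu$ is mixing and fully supported, and $\W^{cu}$ is ergodic for $\mu$.
\item[(G2)] There is $\vartheta<1$ such that, for every H\"older $F$ supported in $B=B_0(x,1)$,
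$$\Big|\int F\,(J\circ f^m-\mu(J))\,d\mu_W\Big|\leq C\vartheta^m\|F\|_{C^\alpha}\,\mu_W(B).$$
\item[(G3)] The squares of $(J^{(N)}-N\mu(J))/\sqrt N$ are uniformly integrable. This follows from the central limit theorem and the convergence of the variances.
\item[(G4)] For $\gamma\in\Z^d$, the homoclinic translation $z\mapsto z+\gamma_{cu}$ sends $\mu$ to a measure bounded by $C_\gamma\,\mu$.
\end{itemize}

\section{Shear and continuous first integrals}\label{secshear}
\subsection{Intermediate foliations}
Let $1\leq j\leq k$, let $V\subset E_{>j}^A$ be a nonzero invariant subspace, and let $S\subset E_j$ be admissible. We define an invariant foliation $\cL=\cL_{V,S}$ by
$$\cL(x):=\{y\in\W^S(x):z_{>j}(y)-z_{>j}(x)\in V\}.$$
The map $(\zeta_x,z_{>j}-z_{>j}(x))$ identifies $\cL(x)$ with $S(x)\times V$. The leaves of $\cL_{V,0}$ are the orbits of $\varphi^j_V$. We say that $S$ is \emph{linear for $V$} if the leaves of $\cL_{V,S}$ are the orbits of $\varphi^{j-1}_{V\oplus S^A}$, for some invariant subspace $S^A\subset E_j^A$. For example, $E_j$ is linear for $V$.

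\begin{lemm}\label{lemcrit}
Let $\Lambda(x):=\{t\in E^A_{\geq j}:\varphi^{j-1}_tx\in\cL(x)\}$. If $\Lambda$ is constant along the leaves of $\W^1$, then $S$ is linear for $V$.
\end{lemm}
\begin{proof}
For each $t$, the set $\{x\in\T^d:t\in\Lambda(x)\}$ is closed and saturated by $\W^1$. By (A1), $\Lambda$ does not depend on $x$. It is therefore a closed invariant subgroup, hence a subspace by (A2). It splits along $E_j^A\oplus E^A_{>j}$, and its projection to $E^A_{>j}$ is $V$.
\end{proof}

\subsection{The shear}
Let $j\geq2$ and $y\in\cL(x)$. The linear holonomy of $\W^S$ inside $\W^{cu}(x)$ is an isomorphism
$$E_{<j}(y)\oplus E_j(y)/S(y)\longrightarrow E_{<j}(x)\oplus E_j(x)/S(x)$$
which preserves the second summand. It sends $E_{<j}(y)$ to the graph of a linear map
$$\sigma(x,y):E_{<j}(x)\to E_j(x)/S(x),$$
which we call the \emph{shear}. The linear holonomy is the limit of $df^n\circ I_n\circ df^{-n}$, where $I_n$ is the Euclidean identification of the normal spaces at $f^{-n}y$ and $f^{-n}x$. The error is $O(e^{-(\chi_j-\eps)n}e^{(\chi_j-\chi_1+2\eps)n})$, so $\sigma$ is $\alpha$-H\"older.

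\begin{lemm}\label{lemplus}
There is an admissible bundle $S^+\supset S$ such that $S^+(x)/S(x)$ contains the images of all the maps $\sigma(x,y)$, $y\in\cL(x)$, and is spanned by them for $x$ in an open dense set. If $S^+=S$, then $S$ is linear for $V$.
\end{lemm}
\begin{proof}
The span of these images is $df$-invariant, and its dimension is lower semicontinuous. Let $O$ be the invariant open set where this dimension is maximal. Near a point of $O$, the span is generated by finitely many maps $\sigma(x,y_i(x))$, where $y_i(x)\in\cL(x)$ is H\"older in $x$. Lemma \ref{lemadm} gives $S^+$, and the inclusion holds outside $O$ by continuity.

Suppose that $S^+=S$, so that $\sigma$ vanishes along $\cL$. Let $t\in\Lambda(x)$, let $c$ be a $C^1$ curve in $\W^{<j}(x)$ starting at $x$, and put $\tilde c(r):=\varphi_t^{j-1}(c(r))$. Thus $\tilde c(r)$ is the intersection of $\W^{\geq j}(c(r))$ with $\W^{<j}(\tilde c(0))$. The set of $r$ such that $\tilde c(r)\in\cL(c(r))$ is closed and contains $0$. We show that it is open.

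Let $r_1$ belong to it. The pairs $(r,y)$ with $y\in\W^S(c(r))\cap\W^{\leq j}(\tilde c(0))$ form a $C^1$ manifold, and they all satisfy $y\in\cL(c(r))$. Since the shear vanishes, this manifold has at each point a unique tangent vector $(1,v)$ with $v\in E_{<j}(y)$. By Peano's theorem, this continuous vector field has an integral curve through $(r_1,\tilde c(r_1))$. Its second component is tangent to $E_{<j}$, so it stays in $\W^{<j}(\tilde c(0))$ and coincides with $\tilde c$. This proves openness.

Hence $\Lambda$ is constant along $\W^{<j}\supset\W^1$, and Lemma \ref{lemcrit} applies.
\end{proof}

Suppose now that $S^+\neq S$. On unstable plaques, choose smooth submersions $\eta=(\eta',\eta'')$ with values in $\R^a\times\R^b$, depending continuously on the plaque. We require the fibers of $\eta$ and of $\eta'$ to be the plaques of $\W^S$ and of $\W^{S^+}$ respectively. Put
$$\Pi(y):=d\eta_y(E_{<j}(y)),\qquad r_n:=e^{-(\chi_j-2\eps)n},\qquad\delta_n:=e^{-4\eps n/\alpha}.$$

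\begin{lemm}\label{lemtrans}
\begin{enumerate}
\item There are points $y_0,\dots,y_N$ in a common plaque of $\cL$, where $y_0$ has a dense forward orbit, with the following property. If $y_0',\dots,y_N'$ are close to them and lie in a common plaque of $\cL$, then each $v\in\{0\}\times\R^b$ is a sum of vectors $v_i\in\Pi(y_i')$ with $|v_i|\leq C|v|$.
\item Let $x,y$ lie in an unstable plaque, with $d(x,y)\leq\delta_n$. Let $v\in\Pi(y)$ with $|v|\leq r_n$. For $n$ large, there is $x'\in\W^{\leq j}(x)$ such that
$$\eta(x')=\eta(x)+v,\qquad d(f^nx,f^nx')\leq Ce^{-\eps n}.$$
\end{enumerate}
\end{lemm}
\begin{proof}
(1) Take $y_0\in O$ with a dense forward orbit, and $y_1,\dots,y_N\in\cL(y_0)$ whose shears span $S^+(y_0)/S(y_0)$. After applying $f^{-m}$ with $m$ large, these points lie in one plaque. For $w\in E_{<j}(y_0')$, the vector $d\eta(\sigma(y_0',y_i')w)$ lies in $\{0\}\times\R^b$. It is the difference of a vector of $\Pi(y_i')$ and a vector of $\Pi(y_0')$, both of size $O(|w|)$. Such vectors span $\{0\}\times\R^b$ when $y_i'=y_i$. By continuity they span it uniformly for nearby configurations.

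(2) Since $E_{<j}$ is $\alpha$-H\"older, there is $x''\in\W^{<j}(x)$ at distance $O(r_n)$ from $x$ with $\eta(x'')=\eta(x)+v+O(r_n\delta_n^\alpha)$. Since $\eta$ is a submersion on $\W^{\leq j}(x)$, we can correct the error by moving a distance $O(r_n\delta_n^\alpha)$ in this leaf. The resulting point $x'$ satisfies
$$d(f^nx,f^nx')\leq Cr_ne^{(\chi_{j-1}+\eps)n}+Cr_n\delta_n^\alpha e^{(\chi_j+\eps)n}\leq Ce^{-\eps n}.\qedhere$$
\end{proof}

\subsection{The weakest direction}
For $j=1$, the shear is replaced by a dilation. Let $J:=\ln\|df|_{E_1}\|>0$ and, for $y\in\W^{cu}(x)$, let
$$\omega(x,y):=\ln\|P_{x,y}\|=\sum_{n\geq1}\big(J(f^{-n}y)-J(f^{-n}x)\big).$$
We say that $\omega$ is \emph{bounded along $V$} if $\omega(x,\varphi^1_tx)$ is bounded on $\T^d\times V$. Otherwise it is unbounded both above and below, since $\omega$ is antisymmetric.

\begin{lemm}\label{lembdd}
If $\omega$ is bounded along $V$, then the zero subbundle of $E_1$ is linear for $V$.
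\end{lemm}
\begin{proof}
For $t\in V$, the map $\varphi^1_t$ sends leaves of $\W^1$ to leaves of $\W^1$ with derivative $e^\omega$. It is thus uniformly bi-Lipschitz for arc length. Arc length and $z_1$-length are comparable for arcs of $z_1$-length at least $1$. Hence $\varphi_t^1$ multiplies the $z_1$-length of such an arc by at most $C$, uniformly in $t$. Conjugating by powers of $f$ extends this to all arcs.

In the coordinate $z$, we therefore have $\varphi^1_t(z)=z+t+w_t(z)$ with $w_t(z)\in E_1^A$, and this map is bi-Lipschitz on the lines parallel to $E_1^A$. It is nonsingular for the Haar measure, with Jacobian $D_t=1+\partial_{z_1}w_t$, and $D_{At}\circ A=D_t$.

The unitary representation $F\mapsto\sqrt{D_t}\,F\circ\varphi^1_t$ of $V$ is measurable, hence strongly continuous. So $\int\sqrt{D_t}\,dz\to1$ as $t\to0$. This integral is unchanged when $t$ is replaced by $A^{-1}t$, so it equals $1$. Since $\int D_t\,dz=1$, we get $D_t=1$ almost everywhere. Thus $w_t$ is constant along $\W^1$, and Lemma \ref{lemcrit} applies.
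\end{proof}

\subsection{Continuous first integrals}
\begin{prop}\label{propcont}
Let $0\leq j\leq k$ and let $V\subset E^A_{>j}$ be a nonzero invariant subspace. Every continuous $\varphi^j_V$-invariant function $G$ on $\T^d$ is constant.
\end{prop}
\begin{proof}
For $j=0$ this is (A1). By induction on $j$, it suffices to find a bundle $S$, linear for $V$, such that $G$ is constant along $\cL_{V,S}$.

\textbf{The case $j=1$.} If $\omega$ is bounded along $V$, take $S=0$. Otherwise, choose $x_n$ and $y_n=\varphi^1_{t_n}x_n$, with $t_n\in V$, such that $\omega(x_n,y_n)\to-\infty$ and $x_n\to x$ in $\T^d$. Let $\Gamma_x$ be the inverse of the homeomorphism
$$(\zeta_x,z_{>1}-z_{>1}(x)):\W^{cu}(x)\to E_1(x)\times E_{>1}^A.$$
By \eqref{eqaff}, uniformly for bounded $(a,t)$,
$$G(\Gamma_{x_n}(a,t))=G(\Gamma_{y_n}(P_{x_n,y_n}a,t))=G(\Gamma_{y_n}(0,t))+o(1).$$
Hence $G$ is constant along $\W^1$ inside the dense leaf $\W^{cu}(x)$, and so everywhere. Take $S=E_1$.

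\textbf{The case $j\geq2$.} Take an admissible $S$ of maximal rank such that $G$ is constant along $\cL_{V,S}$. By Lemma \ref{lemplus}, it suffices to show that $S^+=S$. Suppose not, and take $y_0,\dots,y_N$ from Lemma \ref{lemtrans}. On the plaque of $\W^{\leq j}$ through $y_i$, the function $G\circ f^n$ has the form $G_n\circ\eta$, where $G_n$ does not depend on $i$.

By Lemma \ref{lemtrans}(2), within distance $O(r_n)$ of $\eta(y_0)$, a translation by $v\in\Pi(y_i)$ with $|v|\leq r_n$ changes $G_n$ by $o(1)$. By Lemma \ref{lemtrans}(1), the same holds for $v\in\{0\}\times\R^b$ with $|v|\leq cr_n$. Applying $f^n$, we see that $G$ has oscillation $o(1)$ on the ball of radius $ce^{\eps n}$ about $f^ny_0$ in its leaf of $\W^{S^+}\cap\W^j$. Since the orbit of $y_0$ is dense, $G$ is constant along $\W^{S^+}\cap\W^j$, hence along $\cL_{V,S^+}$. This contradicts maximality.
\end{proof}

\subsection{Differentiability of the linear coordinates}
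\begin{prop}\label{proprig}
Let $S\subset E_j$ be linear for $V$, and put $\bar z_j:=z_j\bmod S^A$. Then $\bar z_j$ is uniformly $C^{1+\alpha}$ along unstable leaves and is constant along $\W^S$. Its differential induces an isomorphism $E_j/S\to E_j^A/S^A$.
\end{prop}
\begin{proof}
Write $\psi_s:=\varphi^{j-1}_s$ for $s\in E_j^A$, and $\bar E:=E_j^A/S^A$. By linearity, $\psi_sx\in\W^S(x)$ if and only if $s\in S^A$. So
$$M_x(s):=\zeta_x(\psi_sx)\bmod S(x)$$
defines a homeomorphism $M_x:\bar E\to E_j(x)/S(x)$.

\textbf{The maps $M_x$ are linear.} Let $\mathcal F_x\subset C^0(\bar E)$ be the span of the components of $M_x$. It has dimension $\dim\bar E$ and depends continuously on $x$. If $y=\varphi^{j-1}_tx$ with $t\in V$, then $\psi_sy\in\W^S(\psi_sx)$ for all $s$. Hence $M_y=P_{x,y}M_x$ and $\mathcal F_y=\mathcal F_x$. By Proposition \ref{propcont}, $\mathcal F_x=\mathcal F$ does not depend on $x$.

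By \eqref{eqaff}, the finite-dimensional space $\mathcal F\oplus\R$ is invariant under translations and under composition with $A$. Translation invariance implies that it consists of exponential polynomials. Their frequencies form a finite set invariant under an expanding linear map, so they vanish. The action of $A$ separates the degrees, so $\mathcal F$ is spanned by homogeneous polynomials.

If such a polynomial has degree $m$, its derivatives of order $m-1$ are linear forms in $\mathcal F$. It is therefore invariant under the common kernel of the linear forms in $\mathcal F$. Since $\mathcal F$ separates points, this kernel is trivial. Counting dimensions gives $\mathcal F=\bar E^*$.

\textbf{Invariance along $\W^{>j}$.} On $E_j/S$ we have $df_x^n=M_{f^nx}A^nM_x^{-1}$. Since $A$ is conformal on $\bar E$ and $M$ is continuous, it follows that
\begin{equation}\label{eqPM}
P_{x,y}=M_yM_x^{-1}\quad\text{on }E_j/S,\qquad y\in\W^{cu}(x).
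\end{equation}
Let $t\in E^A_{>j}$ be arbitrary and $y=\varphi_t^jx$. By \eqref{eqaff} and \eqref{eqPM}, the points $\psi_sy$ and $\varphi^j_t\psi_sx$ lie on the same leaf of $\W^S$. They have the same $z_{>j}$-coordinate, hence the same $\bar z_j$-coordinate. This means that the continuous function
$$u_t(x):=\bar z_j(\varphi^j_tx)-\bar z_j(x)$$
is $\psi$-invariant. It is constant by Proposition \ref{propcont}, applied to $j-1$ and $E_j^A$. Then $t\mapsto u_t$ is linear and $u_{At}=Au_t$. Since $A$ has disjoint spectra on $E^A_{>j}$ and $\bar E$, we get $u_t=0$.

Consequently, $\bar z_j-\bar z_j(x)=M_x^{-1}(\zeta_x\bmod S(x))$ on $\W^{\geq j}(x)$. By \eqref{eqPM}, the derivative of $\bar z_j$ along $\W^{\geq j}$ is H\"older on unstable leaves. Finally, $\bar z_j$ is constant along the transverse foliation $\W^{<j}$. The proposition follows.
\end{proof}

\section{Measurable first integrals}\label{secmeasint}
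\subsection{A chain of foliations}\label{secchain}
Start from $V_k:=E_u^A$. For $j=k,\dots,1$ we define a bundle $K_j\subset E_j$ which is linear for $V_j$, and we set $V_{j-1}:=V_j\oplus K_j^A$.
\begin{itemize}
\item If $j\geq2$, we iterate $S\mapsto S^+$ from $S=0$, with $V=V_j$, until it stabilizes at $K_j$.
\item If $j=1$, we take $K_1=0$ when $\omega$ is bounded along $V_1$, and $K_1=E_1$ otherwise.
\end{itemize}
The foliations $\cL_{V_j,S}$ met in this process form an increasing chain. It starts at $\W^u$ and ends at the linear foliation $\cL_0$ by orbits of $\varphi^0_{V_0}$.

Let $\tau_j:=z_{>j}\bmod V_j$, so that $\tau_j=(\bar z_i)_{j<i\leq k}$. By Proposition \ref{proprig}, $\tau_j$ is $C^{1+\alpha}$ on unstable leaves, and is a submersion on the leaves of $\W^{>j}$. Hence the plaques of $\cL=\cL_{V_j,S}$ are the fibers of a $C^{1+\alpha}$ submersion $p=(\eta,\tau_j)$, where $\eta$ defines $\W^S$. For $\cL_0$ we take $p=\tau_0$. We complete $p$ to a chart $(p,q)$ as in (G0).

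For a function $F\geq0$ of $p$ and $r\in\{1,2\}$, we have
\begin{equation}\label{eqproj}
C^{-1}\avg_{B_n(x,r)}F\circ p\ \leq\ \avg_{p(B_n(x,r))}F\ \leq\ C\avg_{B_n(x,2r)}F\circ p .
\end{equation}
The outer averages are for $\mu_W$, and the middle one is for Lebesgue measure. Moreover, $p(B_n(x,1))$ and $p(B_n(x,2))$ have comparable volumes. For $n=0$ these statements follow from (G0). The general case follows by applying $f^n$. Indeed, the map induced by $f^n$ on the variable $p$ has Jacobian comparable to a constant times $|\det df^n|_{E_{\leq j}/S}|$, which has bounded distortion on $B_n(x,4)$.

To treat both theorems at once, let $\theta\in(E_u^A)^*$. A bounded measurable function $g$ on $\T^d$ is \emph{$\theta$-equivariant along $\cL$} if, on almost every unstable leaf $W$, the function
$$\bar g:=e^{-2\pi i\theta(z_{>k})}g$$
agrees $\mu_W$-almost everywhere with a function constant on the leaves of $\cL$. Since these leaves are connected, it suffices to check that $\bar g$ is almost everywhere independent of $q$ in each chart. For $\theta=0$, these are the bounded functions measurable for an $f$-invariant $\sigma$-algebra, which we denote by $\cI(\cL)$.

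\subsection{The linear foliation}\label{seclin}
The measure $\mu$ is in general singular in the coordinate $z$, so the next statement does not follow from (A1).

\begin{prop}\label{proplin}
The $\sigma$-algebra $\cI=\cI(\cL_0)$ is trivial.
\end{prop}
\begin{proof}
Let $T:=E^A_{cu}/V_0$, and let $\Phi$ be a bounded real function generating $\cI$ modulo null sets. On almost every unstable leaf $W$ we have $\Phi=\Phi_W\circ\tau_0$, with $\Phi_W\in L^\infty(T)$. The group of periods of $\Phi_W$ is closed. By (G1), it is almost surely equal to a fixed group $\Lambda$. Each of $\Phi$ and $\Phi\circ f$ is a function of the other, so $A\Lambda=\Lambda$. By (A2), $\Lambda$ is a subspace. If $\Lambda=T$, then $\Phi$ is constant by (G1).

Suppose that $\Lambda\neq T$. Choose a nonzero complex linear form $\xi$ on $T/\Lambda$ with $\xi\circ A=\lambda\xi$, and view it as a form on $\R^d$ vanishing on $E_s^A$. The map
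$$x\mapsto\Phi_W(\tau_0(x)+\cdot)\in L^1_{\rm loc}(T),\qquad W=\W^{cu}(x),$$
is $\cI$-measurable, so it is a function of $\Phi(x)$. Therefore, for $x,x'$ outside a null set and on the same unstable leaf,
\begin{equation}\label{eqdet}
\Phi(x)=\Phi(x')\ \Longrightarrow\ \tau_0(x)-\tau_0(x')\in\Lambda\ \Longrightarrow\ \xi(z(x))=\xi(z(x')).
\end{equation}

Let $\cP$ be a Markov partition of small diameter, and fix a lift of each rectangle. The atoms of $\cP^-:=\bigvee_{i\geq0}f^i\cP$ are the unstable plaques of the rectangles. Put $\cP_n:=\bigvee_{i=0}^nf^{-i}\cP$. Let $\cQ_n$ be the finite partition which records the rectangle of $x$ and the cell of the grid $\lambda^{-n}\Z[i]$ containing $\xi(z(x))$, computed in the chosen lift. We estimate $H(\cQ_n\mid\cI)$ in two ways.

\textbf{Upper bound.} Let $h_0:=H(\cP\mid f\cP^-\vee\cI)$. Since $\cI$ is invariant,
$$H(\cP_n\mid\cI)=nh_0+o(n),\qquad H(\cP_n\mid\cP^-\vee\cI)=nh_0.$$
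An atom of $\cP_n$ meets a bounded number of atoms of $\cQ_n$, because $\xi\circ A^n=\lambda^n\xi$. By \eqref{eqdet}, $\cQ_n$ is measurable for $\cP^-\vee\cI$. Hence
\begin{align*}
H(\cQ_n\mid\cI)&=H(\cP_n\vee\cQ_n\mid\cI)-H(\cP_n\mid\cQ_n\vee\cI)\\
&\leq H(\cP_n\mid\cI)+C-H(\cP_n\mid\cP^-\vee\cI)=o(n).
\end{align*}

\textbf{Lower bound.} First, $h_0>0$. Otherwise $\cP^-\vee\cI$ would be invariant, hence equal to the whole $\sigma$-algebra. This is impossible, since $\Phi$ does not depend on $q$ in the charts $(p,q)$.

Next, we may scale $\xi$ so that its coefficients are algebraic integers of $\mathbb Q(\lambda)$. By irreducibility, $\xi(\gamma)\neq0$ for $\gamma\in\Z^d\setminus\{0\}$. Taking the norm of $\xi(\gamma)$ gives
\begin{equation}\label{eqliou}
|\xi(\gamma)|\geq c|\gamma|^{-d}.
\end{equation}
Consider two typical points in the same atom of $\cQ_n\vee f^m\cP^-\vee\cI$. Lift the first to a point $x$ in the chosen lift of its rectangle. Lift the second to the point $x'$ in the same lifted atom of $f^m\cP^-$. Then $x'-\gamma$ lies in the chosen lift of the rectangle, for some $\gamma\in\Z^d$ with $|\gamma|\leq e^{Cm}$. By \eqref{eqdet}, $|\xi(\gamma)|\leq2|\lambda|^{-n}$.

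If $n=C_1m$ with $C_1$ a large integer, \eqref{eqliou} forces $\gamma=0$. The two points then lie in the same atom of $\cP^-$. It follows that
$$H(\cQ_{C_1m}\mid\cI)\geq H(\cQ_{C_1m}\mid f^m\cP^-\vee\cI)\geq H(\cP^-\mid f^m\cP^-\vee\cI)=mh_0.$$
This contradicts the upper bound.
\end{proof}

\subsection{Extra invariance from the shear}
\begin{prop}\label{propshear}
Let $j\geq2$. If $g$ is $\theta$-equivariant along $\cL=\cL_{V_j,S}$, then it is $\theta$-equivariant along $\cL^+=\cL_{V_j,S^+}$.
\end{prop}
\begin{proof}
We may assume that $S^+\neq S$. We work on unstable plaques near the points $y_0,\dots,y_N$ of Lemma \ref{lemtrans}, with charts $(p,q)$ depending continuously on the plaque. Write $p=(p',p'')$, where $p'=(\eta',\tau_j)$ defines $\cL^+$ and $p''=\eta''$. We regard vectors of $\Pi(y)$ as vectors of the $p$-space with zero $\tau_j$-component. There are cubes $Q$ in the $p$-space and $Q_0,\dots,Q_N$ in the $q$-space such that Lemma \ref{lemtrans}(1) applies to the points $y_i'=(p,q_i)$, for all $p\in Q$, all $q_i\in Q_i$, and an open set of plaques. On almost every plaque, $\bar g\circ f^n=g_n\circ p$ for some function $g_n$.

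\textbf{Translations in the slow directions.} Let $\kappa>0$, and choose a continuous $G$ with $\|g-G\|_{L^1(\mu)}\leq\kappa$. Choose $m$ such that $e^{-2\pi i\theta(z_{>k})}G$ oscillates by at most $\kappa$ on each box $B_m(x,4)$. Put $\mathcal E_n:=|g-G|\circ f^n+\kappa$. On each box $B_{n+m}(x,4)$ we then have $|g_n\circ p-c_x|\leq\mathcal E_n$ for some constant $c_x$. Below, $n$ is large in terms of $m$, and the constants $C$ do not depend on $\kappa,m,n$.

Let $d(x,y)\leq\delta_n/2$, and let $v\in\Pi(y)$ with $|v|\leq r_n$. Since $\tau_j$ is constant along $\W^{\leq j}$, Lemma \ref{lemtrans}(2) gives
$$p(B_{n+m}(x,1))+v\subset p(B_{n+m}(x,2)).$$
By \eqref{eqproj}, we deduce
\begin{equation}\label{eqbox}
\avg_{B_{n+m}(x,1)}|g_n(p+v)-g_n(p)|\leq C\avg_{B_{n+m}(x,4)}\mathcal E_n .
\end{equation}

Cut the chart into cubes $I\times I'$ of side $c\delta_n^{1/\alpha}$, so that $3I\times3I'$ has diameter at most $\delta_n/2$ in the leaf. Since $\eps$ is small, this side is much larger than $r_n$ and than the diameter of the boxes $B_{n+m}(x,4)$ in the chart. Cover $2I\times I'$ by boxes $B_{n+m}(x,1)$ whose fourfold enlargements have bounded overlap. Summing \eqref{eqbox} yields
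\begin{equation}\label{eqcube}
\int_{2I}|g_n(p+v)-g_n(p)|\,dp\leq\frac{C}{|I'|}\int_{3I\times3I'}\mathcal E_n\,dp\,dq
\end{equation}
for all $v\in\Pi(y)$ with $|v|\leq r_n$, where $y$ is the center of $I\times I'$.

\textbf{Translations along $S^+$.} For each small cube $I\subset Q$ and each $i$, choose the small cube $I_i'\subset Q_i$ which minimizes the right side of \eqref{eqcube}. This minimum is at most the average over all small cubes of $Q_i$. Let $v''\in\R^b$ with $|v''|\leq cr_n$. Decompose $(0,v'')$ by Lemma \ref{lemtrans}(1) at the centers of the cubes $I\times I_i'$, and apply \eqref{eqcube} to each summand. Summing over $I$, and shrinking $Q$ slightly, we get
$$\int_Q|g_n(p',p''+v'')-g_n(p',p'')|\,dp\leq C\int\mathcal E_n\,dp\,dq,$$
where the last integral is over the whole plaque.

Let $\hat g_n(p)$ be the average of $g_n(p',p''+v'')$ over $|v''|\leq cr_n$. We integrate the last inequality over the plaques. Since $\mu(\mathcal E_n)\leq2\kappa$ and $\kappa$ is arbitrary, we obtain, for a fixed nonempty open set $U$,
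\begin{equation}\label{eqL1}
\int_U|g_n-\hat g_n|\circ p\ d\mu\longrightarrow0 .
\end{equation}

\textbf{Conclusion.} Define a bounded function on $\T^d$ by
$$\Theta(x):=\inf_u\ \avg_{B_0(x,1)}|\bar g-u|,$$
where $u$ ranges over the measurable functions constant on the leaves of $\cL^+$. The function $\hat g_n$ is $C/r_n$-Lipschitz in $p''$. Since $\cL^+\subset\W^{\geq j}$, a leaf of $\cL^+$ meets $B_n(x,1)$ in a set of diameter $O(e^{-(\chi_j-\eps)n})$. On this set $\hat g_n\circ p$ oscillates by $O(e^{-\eps n})$. Hence
$$\Theta(f^nx)\leq\avg_{B_n(x,1)}|g_n-\hat g_n|\circ p+Ce^{-\eps n}.$$
By \eqref{eqL1}, $\int_{U'}\Theta\circ f^n\,d\mu\to0$ for any open set $U'\Subset U$. Since $\mu$ is mixing, $\Theta=0$ almost everywhere, which is the assertion.
\end{proof}

\subsection{Extra invariance in the weakest direction}
\begin{prop}\label{propweak}
Suppose that $\omega$ is unbounded along $V_1$. If $g$ is $\theta$-equivariant along $\cL=\cL_{V_1,0}$, then it is $\theta$-equivariant along $\cL_0$.
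\end{prop}
\begin{proof}
In $W=\W^{cu}(x)$, the leaves of $\cL$ are the fibers of $p=(\zeta_x,\tau_1)$, and those of $\cL_0$ are the fibers of $\tau_1$. Identify $E_1(x)$ isometrically with $\R$, and write $\bar g=g_x\circ p$. The set of $x$ such that $a\mapsto g_x(a,\tau_1(x))$ is not almost everywhere constant belongs to $\cI(\cL_0)$. If it is null, we are done. By Proposition \ref{proplin}, we may therefore assume that it has full measure. We show that $\omega$ is then bounded along $V_1$.

\textbf{The Birkhoff sums of $J$ are almost $\cI(\cL)$-measurable.} Let
$$m(x,r):=\avg_{|a|\leq r}|g_x(a,\tau_1(x))-g_x(0,\tau_1(x))|.$$
For almost every $x$, this function of $r$ is not identically zero. It tends to $0$ as $r\to0$, by Lebesgue's differentiation theorem. Hence
$$b(x):=\ln\inf\Big\{r>0:m(x,r)\geq\tfrac12\sup_{r'}m(x,r')\Big\}$$
is finite almost everywhere. By \eqref{eqaff}, $b(y)-b(x)=\omega(x,y)$ for $y\in\cL(x)$. We also have
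$$J^{(N)}(y)-J^{(N)}(x)=\omega(f^Nx,f^Ny)-\omega(x,y).$$
So $J^{(N)}+b-b\circ f^N$ is $\cI(\cL)$-measurable. Now $(b-b\circ f^N)/\sqrt N\to0$ in measure. Truncating the normalized sums and using (G3), we obtain
\begin{equation}\label{eqdist}
\operatorname{dist}_{L^2(\mu)}\big(J^{(N)},L^2(\cI(\cL))\big)=o(\sqrt N).
\end{equation}

\textbf{A covariance identity.} Let $F$ be a bounded measurable function on $\R^d$ with compact support. Suppose that it is uniformly H\"older on unstable leaves and that $p_*(F\mu_W)=0$ for each $W$. We claim that, for almost every $W$,
\begin{equation}\label{eqcov}
\sum_{m\in\Z}\int F\cdot J\circ f^m\,d\mu_W=0.
\end{equation}

Let $F_0$ be the sum of the integer translates of $F$. It is orthogonal to $L^2(\cI(\cL))$, and so is $F_0^{(N)}$. The function $F$ has zero integral on each leaf, and $f^{-1}$ contracts unstable leaves. Hence $\mu(F_0\cdot u\circ f^{-m})$ decays exponentially as $m\to+\infty$, for every $u$ which is uniformly H\"older on unstable leaves. Taking $u=F_0$ gives $\|F_0^{(N)}\|_{L^2}=O(\sqrt N)$. Taking $u=J$ and using (G2), we see that $\mu(F_0\cdot J\circ f^m)$ decays exponentially in $|m|$. By \eqref{eqdist} and the Cauchy--Schwarz inequality,
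$$\sum_{m\in\Z}\mu(F_0\cdot J\circ f^m)=\lim_{N\to+\infty}\frac1N\,\mu\big(F_0^{(N)}J^{(N)}\big)=0.$$
The same applies to the product of $F$ with any bounded measurable function of $z_s$. This gives \eqref{eqcov}.

\textbf{The test function.} Let $y=\varphi^1_tx$ with $t\in V_1$, and suppose that $K:=\omega(x,y)$ is large. Use the coordinates $p=(\zeta_y,\tau_1)$, and normalize $\mu_W$ by $\mu_W(B_0(y,1))=1$. For each point $w$, let $\beta_w\geq0$ be a uniformly Lipschitz bump function, supported in $B_0(w,1)$ and equal to $1$ on $B_0(w,1/2)$. By (G0), the density $\varrho_y$ of $p_*(\beta_y\mu_W)$ is uniformly H\"older. It is at least $c$ on a ball of fixed radius about $p(y)=p(x)$.

Let $n$ be the least integer such that $J^{(n)}(x)\geq K+C_0$. By \eqref{eqaff},
$$\zeta_y=\pm e^{K-J^{(n)}(x)}\,\zeta_{f^nx}\circ f^n.$$
We can therefore fix $C_0$, independently of $K$, so that $p(B_n(x,1))$ lies in the above ball when $K$ is large. Let $F_x$ be the multiple of $\beta_{f^nx}\circ f^n$ with $\mu_W$-integral $1$. Let $\varrho_x$ be the density of $p_*(F_x\mu_W)$, and set
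$$F_y:=\beta_y\cdot(\varrho_x/\varrho_y)\circ p,\qquad F:=F_y-F_x.$$
Then $p_*(F\mu_W)=0$. We make the same construction on all nearby unstable leaves, with the same $t$ and $n$. After an arbitrarily small change of $x$, we may thus assume that \eqref{eqcov} holds on $W$. We split this sum into three parts.

The functions $F_x$ and $F_y$ are probability densities supported in $B_0(x,1)$ and $B_0(y,1)$. By the definition of $\omega$, the terms with $m<0$ add up to $K+O(1)$.

On $B_n(x,1)$ we have $J^{(n)}=K+O(1)$. So the terms with $0\leq m<n$ add up to at least $n\min J-K-C$.

The terms with $m\geq n$ add up to $O(1)$. For $F_x$, this follows from (G2), after subtracting $\mu(J)$ from $J$. For $F_y$, let $\Delta_n$ be the absolute value of the determinant of $A^n$ on $E_{>1}^A/V_1$. By (G0) at $f^nx$, the function $\varrho_x/\Delta_n$ is uniformly H\"older in the variables $(\zeta_y,A^n\tau_1)$, and its support has bounded diameter in these variables. Hence $F_y\circ f^{-n}$ has H\"older norm $O(\Delta_n)$, and the boxes $B_n(\cdot,1)$ meeting the support of $F_y$ cover a set of measure $O(1/\Delta_n)$. A partition of unity subordinate to such boxes, together with (G2), gives
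$$\sum_{m\geq n}\Big|\int F_y\,(J\circ f^m-\mu(J))\,d\mu_W\Big|\leq C.$$

All these constants are independent of $K$. So \eqref{eqcov} gives $n\min J\leq C$. Hence $K\leq n\max J$ is bounded, which is a contradiction.
\end{proof}

\subsection{Proof of ergodicity}
\begin{proof}[Proof of Theorem \ref{thA} and Corollary \ref{cor}]
Each nontrivial step of the chain of \S\ref{secchain} is covered by Proposition \ref{propshear} or Proposition \ref{propweak}. Therefore
\begin{equation}\label{eqchain}
g\text{ is $\theta$-equivariant along }\W^u\ \Longrightarrow\ g\text{ is $\theta$-equivariant along }\cL_0.
\end{equation}
Taking $\theta=0$ and using Proposition \ref{proplin}, we see that $\cI(\W^u)$ is trivial. This proves Theorem \ref{thA}.

The $\W^u$-saturation of a nonempty open set is open and has positive measure, so it has full measure. Intersecting over a countable basis of open sets gives Corollary \ref{cor}, since $\mu$ is fully supported.
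\end{proof}

\section{Weak mixing of the Margulis action}\label{secwm}
\begin{proof}[Proof of Theorem \ref{thB}]
Let $\mu=\mu_{J^c_f}$. An action by translations has nonconstant eigenfunctions, so the two cases exclude each other. If all the bundles $K_j$ vanish, then $\W^u=\cL_0$ and we are in the first case. Assume that $K_j^A\neq0$ for some $j$.

Let $g\neq0$ satisfy $g\circ\varphi_t=e^{2\pi i\theta(t)}g$. By Theorem \ref{thA}, we may assume that $|g|=1$, and it suffices to show that $\theta=0$. The function $g$ is $\theta$-equivariant along $\W^u$. By \eqref{eqchain}, we have $\bar g=g_W\circ\tau_0$ on almost every unstable leaf $W$. The map
$$x\mapsto g_W(\tau_0(x)+\cdot)/g_W(\tau_0(x))$$
is $\cI(\cL_0)$-measurable, hence constant by Proposition \ref{proplin}. So $g_W$ is a multiple of a character which does not depend on $W$. In other words, there is a real linear form $\xi$ on $\R^d$ such that
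$$g=c_W\,e^{2\pi i\xi(z)}\quad\text{on almost every }W.$$
This form equals $\theta$ on $E_u^A$ and vanishes on $K_j^A$. We take it to vanish on $E_s^A$.

Let $\gamma\in\Z^d$, and let $T_\gamma$ be the map given by $z\mapsto z+\gamma_{cu}$. It preserves each unstable leaf, and it is nonsingular by (G4). Hence
$$g\circ f^n\circ T_\gamma=e^{2\pi i\xi(A^n\gamma)}\,g\circ f^n\quad\text{almost everywhere}.$$
On the torus, $T_\gamma$ is also the translation by $-\gamma_s$. So $d(f^nT_\gamma x,f^nx)\to0$ uniformly. Approximating $g$ in $L^1(\mu)$ by continuous functions and using (G4), we get
$$\|g\circ f^n\circ T_\gamma-g\circ f^n\|_{L^1(\mu)}\to0.$$
Thus $\xi(A^n\gamma)\to0$ modulo $1$, for every $\gamma\in\Z^d$.

This says that $\xi$ lies on the stable manifold of $0$ for the transpose of $A$ on the dual torus. So $\xi$ coincides on $E^A_{cu}$ with a linear form with integer coefficients. That form vanishes on $K_j^A$, which is dense in $\T^d$ by (A1). It is therefore zero, and $\theta=0$.
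\end{proof}

\begin{thebibliography}{BEFRH}
\bibitem[ALOS]{ALOS} S. Alvarez, M. Leguil, D. Obata, B. Santiago, \emph{Rigidity of $U$-Gibbs measures near conservative Anosov diffeomorphisms on $\T^3$}, arXiv:2208.00126.
\bibitem[An]{An} D. V. Anosov, \emph{Geodesic flows on closed Riemannian manifolds of negative curvature}, Trudy Mat. Inst. Steklov 90 (1967).
\bibitem[ACW]{ACW} A. Avila, S. Crovisier, A. Wilkinson, \emph{Minimality of strong foliations of Anosov and partially hyperbolic diffeomorphisms}, arXiv:2504.01085.
\bibitem[Bo]{Bo} R. Bowen, \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.
\bibitem[BEFRH]{BEFRH} A. Brown, A. Eskin, S. Filip, F. Rodriguez Hertz, \emph{Measure rigidity for generalized u-Gibbs states and stationary measures via the factorization method}, arXiv:2502.14042.
\bibitem[BSYY]{BSYY} J. Buzzi, Y. Shi, F. Yang, J. Yang, \emph{Margulis measures on expanding foliations: construction and rigidity}, arXiv:2607.13556.
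\bibitem[FPS]{FPS} T. Fisher, R. Potrie, M. Sambarino, \emph{Dynamical coherence of partially hyperbolic diffeomorphisms of tori isotopic to Anosov}, Math. Z. 278 (2014).
\bibitem[GaSh]{GaSh} S. Gan, Y. Shi, \emph{Rigidity of center Lyapunov exponents and $su$-integrability}, Comment. Math. Helv. 95 (2020).
\bibitem[Gar]{Gar} A. Garsia, \emph{Entropy and singularity of infinite convolutions}, Pacific J. Math. 13 (1963).
\bibitem[Go]{Go} A. Gogolev, \emph{Smooth conjugacy of Anosov diffeomorphisms on higher dimensional tori}, J. Mod. Dyn. 2 (2008).
\bibitem[GKS]{GKS} A. Gogolev, B. Kalinin, V. Sadovskaya, \emph{Local rigidity for Anosov automorphisms}, Math. Res. Lett. 18 (2011).
\bibitem[GMK]{GMK} A. Gogolev, I. Maimon, A. N. Kolmogorov, \emph{A numerical study of Gibbs $u$-measures for partially hyperbolic diffeomorphisms on $\T^3$}, Exp. Math. 28 (2019).
\bibitem[GoSh]{GoSh} A. Gogolev, Y. Shi, \emph{Joint integrability and spectral rigidity for Anosov diffeomorphisms}, arXiv:2207.00704.
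\bibitem[HPS]{HPS} M. Hirsch, C. Pugh, M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.
\bibitem[Hu1]{Hu1} T. Humbert, \emph{Unstable entropy for Anosov diffeomorphisms on the $3$-torus}, arXiv:2509.09520.
\bibitem[Hu2]{Hu2} T. Humbert, \emph{Unstable entropy for Anosov diffeomorphisms on tori isotopic to Anosov linear maps}, arXiv:2610.24647.
\bibitem[KS1]{KS1} B. Kalinin, V. Sadovskaya, \emph{Cocycles with one exponent over partially hyperbolic systems}, Geom. Dedicata 167 (2013).
\bibitem[KS2]{KS2} B. Kalinin, V. Sadovskaya, \emph{Normal forms on contracting foliations: smoothness and homogeneous structure}, Geom. Dedicata 183 (2016).
\bibitem[KS3]{KS3} B. Kalinin, V. Sadovskaya, \emph{Rigidity of strong and weak foliations}, arXiv:2509.13986.
\bibitem[Ka]{Ka} A. Katz, \emph{Measure rigidity of Anosov flows via the factorization method}, Geom. Funct. Anal. 33 (2023).
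\bibitem[Ma]{Ma} B. Marcus, \emph{Ergodic properties of horocycle flows for surfaces of negative curvature}, Ann. of Math. 105 (1977).
\bibitem[Mo]{Mo} C. C. Moore, \emph{The Mautner phenomenon for general unitary representations}, Pacific J. Math. 86 (1980).
\bibitem[PP]{PP} W. Parry, M. Pollicott, \emph{Zeta functions and the periodic orbit structure of hyperbolic dynamics}, Ast\'erisque 187--188 (1990).
\bibitem[Po]{Po} R. Potrie, \emph{Partial hyperbolicity and foliations in $\T^3$}, J. Mod. Dyn. 9 (2015).
\bibitem[RGZ]{RGZ} Y. Ren, S. Gan, P. Zhang, \emph{Accessibility and homology bounded strong unstable foliation for Anosov diffeomorphisms on $3$-torus}, Acta Math. Sin. (Engl. Ser.) 33 (2017).
\end{thebibliography}
\end{document}
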